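\documentclass[11pt]{article}
\usepackage[width=16.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\GK}{\mathcal{GK}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Generalized K\"ahler classes and a global potential\\ in dimension four}
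\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the generalized K\"ahler structures with nonzero Poisson tensor on compact four-manifolds. By a theorem of Bischoff, Gualtieri and Zabzine, a structure of symplectic type is a positive brane in a holomorphic symplectic Morita equivalence. That theorem does not say which Morita equivalences occur, or which metrics each of them carries. We show that over a compact Poisson surface, a generalized K\"ahler structure of any type amounts to a cohomology class and one globally defined real function, subject to explicit cohomological conditions. Each generalized K\"ahler class is homeomorphic to $C^\infty(M)/\R$. In symplectic type, the Morita equivalence depends only on the de Rham class of the symplectic form, and if the Poisson structure has a zero then every K\"ahler class occurs. In higher dimensions we prove a partial result: a structure of symplectic type whose complex structures make an acute angle is determined by its holomorphic Poisson structure, its de Rham class and its volume form.
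\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

On a compact complex manifold, the space of K\"ahler metrics is described by two global theorems. The $\del\delbar$-lemma says that metrics in the same cohomology class differ by $dd^c$ of a function. Yau's theorem \cite{Yau} says that each volume form of the correct mass belongs to exactly one of them. A K\"ahler metric is therefore a cohomology class together with an arbitrary function, taken modulo constants.

Generalized K\"ahler geometry, introduced by Gates, Hull and Ro\v{c}ek \cite{GHR}, involves two complex structures $I_\pm$ which are Hermitian for one metric $g$. Their commutator gives holomorphic Poisson structures $\sigma_\pm$ on $X_\pm=(M,I_\pm)$ \cite{AGG,Hi1}. For structures of symplectic type, Bischoff, Gualtieri and Zabzine \cite[Theorem 4.3]{BGZ} identified the holomorphic data with a Morita equivalence $Z$ between $\sigma_+$ and $\sigma_-$, and the metric with a positive Lagrangian brane bisection of $Z$. \'Alvarez, Gualtieri and Jiang \cite{AGJ} extended this description to arbitrary type by means of double groupoids. Both theorems provide a local potential, but neither provides an analogue of the two global theorems above. Three questions remain. Which classes contain a metric? Do cohomologous metrics belong to the same $Z$, and are their branes Hamiltonian isotopic? Is there a global function which parametrizes them?

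Answers are known in special cases. Goto \cite{Go} and Gualtieri \cite{Gu} construct metrics when the Poisson structure is small. Apostolov, Streets and Ustinovskiy \cite{ASU} show that the path components of the space of cohomologous metrics are swept out by Hamiltonian flows, and that the torus-invariant metrics on a toric variety form a connected set. Streets \cite[Corollary 1.4]{St} has recently used the pluriclosed flow to prove contractibility on Calabi--Yau manifolds. In general the space was not known to be connected; see \cite{APS,St}.

In this paper we answer all three questions for compact four-manifolds. We do not assume symplectic type, smallness, symmetry, or the existence of a K\"ahler metric, and the Poisson structure may vanish on an arbitrarily singular divisor. The idea is to prescribe the angle between $I_+$ and $I_-$. Once the angle is fixed, the generalized K\"ahler equations become a linear equation and a complex Monge--Amp\`ere equation, and the latter can be solved by known theorems.

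The paper is organized as follows. In Section~\ref{angle}, we recall the four-dimensional linear algebra of Apostolov, Gauduchon and Grantcharov \cite{AGG}, and write the equations in terms of the angle function $p$ and the Hermitian form $\omega_-$. In Section~\ref{model}, we collect the analytic input, which consists of Buchdahl's positivity criterion and the Hermitian version of Yau's theorem.

Section~\ref{class} contains our main result, Theorem~\ref{main}: a generalized K\"ahler structure is determined by $p$ and the Aeppli class of $\omega_-$, and a pair of this kind occurs exactly when it satisfies two cohomological conditions. As a corollary, every surface with odd first Betti number and a disconnected anticanonical divisor is generalized K\"ahler.

In Section~\ref{flows}, we prove a generalized $\del\delbar$-lemma, Theorem~\ref{ddbar}, which decides when two structures are related by a Hamiltonian flow, and shows that each equivalence class is homeomorphic to $C^\infty(M)/\R$. In Section~\ref{morita}, we return to symplectic type. We list the de Rham classes which occur, show that the metrics in one class correspond to a convex set of volume forms (Theorem~\ref{symp}), and prove that they are Hamiltonian isotopic branes in a single Morita equivalence (Theorem~\ref{branes}).

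Finally, in Section~\ref{higher}, we consider arbitrary dimension. There we fall short of a classification, and in particular we do not prove connectedness. We do prove, in Theorem~\ref{acute}, that structures of symplectic type with acute angle are determined by their class and volume form, and that the volume forms which occur form an open set when the Poisson structure is integrable.

\section{The angle function}\label{angle}

A \emph{generalized K\"ahler} (GK) structure is a Riemannian metric $g$ with two orthogonal complex structures $I_\pm$, whose Hermitian forms $\omega_\pm=gI_\pm$ satisfy
\[
d^c_+\omega_++d^c_-\omega_-=0,\qquad dd^c_\pm\omega_\pm=0 .
\]
We do not ask the $3$-form $d^c_+\omega_+$ to be exact. Our conventions are those of \cite{BGZ}: tensors are viewed as bundle maps by contraction in the first slot, $d^c=i(\delbar-\del)$, and
\[
Q=\tfrac12[I_-,I_+]g^{-1},\qquad \sigma_\pm=-\tfrac14(I_\pm Q+iQ).
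\]
The bivectors $\sigma_\pm$ are holomorphic Poisson structures \cite{AGG,Hi1}. We say that the GK structure lies \emph{over} $(X,\sigma)$ if $X=(M,I_-)$ and $\sigma=\sigma_-$. Spaces of GK structures carry the $C^\infty$ topology, and volume forms are always smooth and positive.

Until Section~\ref{higher}, $X$ is a compact connected complex surface and $\sigma$ is a holomorphic Poisson structure which is not identically zero. (If $Q=0$, a GK four-manifold is K\"ahler or belongs to the family classified in \cite{AG}.) Let $D$ be the divisor of $\sigma$, which may be empty or nonreduced. On $M\setminus D$ put
\[
B=Q^{-1},\qquad A=BI_-,\qquad \Omega=A+iB .
\]
Then $\Omega=\sigma^{-1}$ is a meromorphic $2$-form with polar divisor $D$, and $A^2=B^2=\frac12\Omega\wedge\overline\Omega$. Contraction with $\sigma$ turns a holomorphic $2$-form into a constant function vanishing on $D$. Hence $H^0(K_X)=0$ if $D\neq\emptyset$, and $H^0(K_X)=\C\,\Omega$ if $D=\emptyset$.

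\begin{definition}
An \emph{angle function} is a smooth real function $p$ on $M$, with $|p|<1$ on $M\setminus D$, such that $(1-p^2)A^2$ extends to a volume form on $M$.
\end{definition}

An angle function equals $\pm1$ on $D$, so it determines a \emph{splitting} $D=D_+\sqcup D_-$, with $p=\pm1$ on $D_\pm$. Given any splitting of $D$ into two disjoint divisors, let $s_\pm$ be the canonical sections of $\mathcal O(D_\pm)$, and fix Hermitian metrics on these bundles. Then $|s_+|^2|s_-|^2A^2$ is a volume form. So $p$ is an angle function with this splitting if and only if both $(1\mp p)/|s_\pm|^2$ are smooth and positive. These $p$ form a convex set, and they are exactly the functions
\begin{equation}\label{pf}
p_f=\frac{|s_-|^2-e^f|s_+|^2}{|s_-|^2+e^f|s_+|^2},\qquad f\in C^\infty(M,\R).
\end{equation}
We use the coordinate $f$ to define continuous and smooth families of angle functions.

\begin{lemma}\label{theta}
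If $p,p'$ are angle functions with the same splitting, then $(p-p')\Omega$, $(p-p')A^2$ and $dp\wedge\Omega$ extend smoothly to $M$. The class $[dp\wedge\Omega]\in H^{2,1}_{\delbar}(X)$ depends only on the splitting, and it vanishes if and only if $D_+$ or $D_-$ is empty.
\end{lemma}
\begin{proof}
Near $D_\pm$, the function $p\mp1$ is $|s_\pm|^2$ times a smooth function. Thus $(p\mp1)\Omega$ and $(p\mp1)A^2$ are smooth there, and so is $dp\wedge\Omega=\delbar\big((p\mp1)\Omega\big)$. This formula also shows that the class depends only on the splitting, and that it vanishes if $D_\mp$ is empty. Conversely, suppose that $dp\wedge\Omega=\delbar\xi$ for a smooth $(2,0)$-form $\xi$. Then $\xi=u\Omega$, where $u$ is a smooth function vanishing on $D$. Since $\delbar(p-u)=0$, the function $p-u$ is constant, and so $p$ is constant on $D$.
\end{proof}

The next statement is a form of the description of bihermitian surfaces by triples of $2$-forms in \cite{AGG}; see also \cite{Hi2}. We give the proof in order to fix signs and to include the points of $D$.

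\begin{proposition}\label{dict}
GK structures over $(X,\sigma)$ correspond bijectively to pairs consisting of an angle function $p$ and a positive $(1,1)$-form $\omega$ on $X$ such that
\begin{align}
\del\omega&=-\tfrac12\,dp\wedge\Omega,\label{lin}\\
\omega^2&=(1-p^2)A^2.\label{MA}
\end{align}
The correspondence is given by $\omega=\omega_-$, $p=-\frac14\tr(I_+I_-)$ and $I_+=pI_-+Q\omega$. On $M\setminus D$, the form $A_+=BI_+$ is closed and
\begin{equation}\label{Aplus}
A_+=\omega+pA,\qquad \omega_+=pA_+-A .
\end{equation}
\end{proposition}
\begin{proof}
Consider a GK structure over $(X,\sigma)$. Orthogonal complex structures on $\R^4$ of opposite orientations commute, so $I_\pm$ have the same orientation. At a point outside $D$ we may therefore write $I_+=pI_-+qI'$, where $q=\sqrt{1-p^2}>0$ and $I'$ is an orthogonal complex structure anticommuting with $I_-$. With $K=I'I_-$ we find
\begin{equation}\label{quat}
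Q=-qKg^{-1},\qquad B=q^{-1}gK,\qquad A=-q^{-1}gI',\qquad BI'=q^{-1}\omega .
\end{equation}
This gives \eqref{MA}, \eqref{Aplus} and the formula for $I_+$. In particular $p$ is an angle function. The form $A_++iB=\sigma_+^{-1}$ is holomorphic for $I_+$, hence closed. Equation \eqref{lin} is the $(2,1)$ component of $d(\omega+pA)=0$.

Conversely, given $(p,\omega)$, define the smooth tensors $g=-\omega I_-$ and $I_+=pI_-+Q\omega$. Outside $D$, \eqref{MA} shows that $K=qg^{-1}B$ is an orthogonal complex structure anticommuting with $I_-$. Put $I'=-KI_-$. Then $Q\omega=qI'$, so $I_+$ is an orthogonal almost complex structure, \eqref{quat} and \eqref{Aplus} hold, and $Q=\frac12[I_-,I_+]g^{-1}$. By \eqref{lin}, the nowhere vanishing form $A_++iB$ is closed. It has type $(2,0)$ for $I_+$, so $I_+$ is integrable. From \eqref{Aplus} we have $d\omega_-=-dp\wedge A$ and $d\omega_+=dp\wedge A_+$. Separating types gives
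\[
d^c_-\omega_-=-dp\wedge B,\qquad d^c_+\omega_+=dp\wedge B,
\]
and these forms are closed. Thus we have a GK structure on $M\setminus D$, and by continuity on $M$.
\end{proof}

\section{The model problem: pluriclosed metrics on surfaces}\label{model}

For fixed $p$, equation \eqref{lin} is linear, and \eqref{MA} prescribes the volume form. When $p$ is constant this is the problem solved by Yau. In general $\omega$ is only \emph{pluriclosed}, meaning that $\del\delbar\omega=0$, and we need the corresponding version of his theorem.

Let $H_A$ be the real Aeppli cohomology of $X$: the space of real pluriclosed $(1,1)$-forms, modulo the forms $\delbar\gamma+\del\bar\gamma$ with $\gamma\in\Omega^{1,0}$. The latter are the $(1,1)$ components of real exact forms. Hence the integral of a pluriclosed form over a curve, or against a closed $(1,1)$-form, depends only on its class. A class is \emph{positive} if it contains a positive form. Positive classes exist by Gauduchon's theorem \cite{Ga}. The operator $\del$ induces a map $\del:H_A\to H^{2,1}_{\delbar}(X)$.

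We use the following standard facts \cite[Chapters IV and VI]{BHPV}. If $b_1$ is even, then $X$ is K\"ahler. In that case the $\del\delbar$-lemma identifies $H_A$ with $H^{1,1}(X,\R)$, so every class $\kappa$ has a closed representative and $\del\kappa=0$. If $b_1$ is odd, then $2h^{0,1}=b_1+1$, and if moreover all plurigenera vanish, then $b_1=1$. The next lemma is also well known; compare \cite{Bu1}.

\begin{lemma}\label{hodge}
Let $X$ be any compact connected complex surface, with a pluriclosed metric $\omega_0$.
\begin{enumerate}
\item There is a decomposition $\Omega^{2,0}=H^0(K_X)\oplus\del\Omega^{1,0}$, orthogonal for $\int\xi\wedge\bar\xi'$, and $\del$ has a continuous linear right inverse on the second summand.
\item If a real pluriclosed $(1,1)$-form $\psi$ has $\int\psi\wedge\omega_0=0$, then $\int\psi^2\le0$. Equality holds only if $\psi=dd^cu$ for some function $u$.
\item If $b_1$ is odd, there is a real exact $(1,1)$-form $\tau$ with $\int\tau\wedge\omega>0$ for every pluriclosed metric $\omega$, and $\del\kappa\neq0$ for every positive class $\kappa$. If $b_1=1$, these classes $\del\kappa$ form an open ray in $H^{2,1}_{\delbar}(X)\cong\C$.
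\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is the Hodge decomposition for $\del$. Indeed $(2,0)$-forms are self-dual, so those in the kernel of $\del^*$ are the holomorphic ones.

For part 2, the elliptic operator $u\mapsto dd^cu\wedge\omega_0$ has index zero, and its kernel consists of the constants. Its image is therefore the space of all $4$-forms of integral zero. Choose $u$ so that $\psi-dd^cu$ is primitive, hence anti-self-dual. Then $\int\psi^2=\int(\psi-dd^cu)^2=-\|\psi-dd^cu\|^2$.

For part 3, consider the map $H^1(M,\R)\to H^{0,1}(X)$. It is injective: if a real closed form has $(0,1)$ component $\delbar u$, then $\Im u$ is pluriharmonic, hence constant, and the form is $d\Re u$. It is not surjective, since $2h^{0,1}>b_1$. Let $\beta$ represent a class outside the image, and put $\tau=d(\beta+\bar\beta)$. If $\tau=dd^cu$, then $\beta+\bar\beta-d^cu$ would be closed with $(0,1)$ component $\beta-i\delbar u$, which is impossible. Since $\int\tau^2=0$, part 2 shows that
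\begin{equation}\label{pair}
\int d(\beta+\bar\beta)\wedge\omega=2\Re\int\beta\wedge\del\omega
\end{equation}
is nonzero for every pluriclosed metric $\omega$. Such metrics form a convex cone, so the sign is constant, and we may take it to be positive. It also follows that $[\del\omega]\ne0$. If $b_1=1$, then $H^{0,1}$ and $H^{2,1}$ are dual complex lines. Applying the identity \eqref{pair} to a nonzero class from $H^1(M,\R)$ shows that the classes $[\del\omega]$ lie on a real line. They lie on one side of the origin and may be rescaled, so they fill a ray.
\end{proof}

We quote two theorems, valid on every compact connected complex surface.

\begin{theorem}[Buchdahl \cite{Bu1,Bu2}]\label{buch}
Let $\psi$ be a real pluriclosed $(1,1)$-form. Suppose that $\int\psi^2>0$, that $\int\psi\wedge\omega_0>0$ for some pluriclosed metric $\omega_0$, and that $\int_C\psi>0$ for every irreducible curve $C$ with $C\cdot C<0$. Then $\psi+dd^cu$ is positive for some smooth function $u$.
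\end{theorem}

\begin{theorem}[Cherrier \cite{Ch}, Tosatti--Weinkove \cite{TW}]\label{TW}
Given a positive $(1,1)$-form $\omega_1$ and a volume form $\mu$, there are a smooth function $u$ and a constant $c$ such that $\omega_1+dd^cu>0$ and $(\omega_1+dd^cu)^2=e^c\mu$.
\end{theorem}

Buchdahl's criterion was applied to the cone of pluriclosed metrics by Streets and Tian \cite{ST}. We use it in the following combination.

\begin{proposition}\label{solve}
Let $\psi$ be a real pluriclosed $(1,1)$-form whose Aeppli class is positive, and let $\mu$ be a volume form with $\int\mu=\int\psi^2$. Then there is a unique positive form $\omega=\psi+dd^cu$ with $\omega^2=\mu$. It depends continuously on $(\psi,\mu)$, and smoothly on the parameter in smooth families.
\end{proposition}
\begin{proof}
Let $\omega_0$ be a metric in the class of $\psi$. We check the hypotheses of Theorem~\ref{buch}. We have $\int\psi^2>0$, and $\int_C\psi=\int_C\omega_0>0$ for every curve. If $b_1$ is even, then $\psi$ has the same pairing as $\omega_0$ with a K\"ahler form, and this is positive. If $b_1$ is odd, then for $t\ge0$
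\[
\int(\psi+t\tau)^2=\int\psi^2+2t\int\tau\wedge\omega_0>0 .
\]
By Lemma~\ref{hodge}(2), the affine function $t\mapsto\int(\psi+t\tau)\wedge\omega_0$ has no zero on $[0,\infty)$. It is positive for large $t$, and therefore at $t=0$.

Theorems~\ref{buch} and~\ref{TW} now give a positive form $\omega=\psi+dd^cu$ with $\omega^2=e^c\mu$. Since $\psi$ is pluriclosed, $\int\omega^2=\int\psi^2$, and so $c=0$. For two solutions we have $dd^c(u-u')\wedge(\omega+\omega')=0$, so $u-u'$ is constant. The linearization of the equation in the unknowns $(u,c)$ is $(\dot u,\dot c)\mapsto2dd^c\dot u\wedge\omega-\dot c\mu$. For each $k$, it is an isomorphism from $C^{k+2,a}/\R\times\R$ to the $4$-forms of class $C^{k,a}$, where $0<a<1$. The implicit function theorem and uniqueness give the last assertion.
\end{proof}

\begin{remark}\label{kahlercone}
When $b_1$ is even, the positive classes are exactly the K\"ahler classes. Indeed, let $\omega_0=\chi+\delbar\gamma+\del\bar\gamma$ be positive, with $\chi$ closed. Squaring $\chi+d(\gamma+\bar\gamma)$ gives $\int\chi^2\geq\int\omega_0^2>0$, so Proposition~\ref{solve} applies to $\chi$.
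\end{remark}

\section{Generalized K\"ahler metrics as angle functions}\label{class}

Suppose that $p$ is an angle function which is constant on $D$. Let $\eps$ be this constant if $D\neq\emptyset$, and let $\eps$ be the mean of $p$ with respect to $A^2$ if $D=\emptyset$. In both cases $(p-\eps)\Omega$ is smooth and orthogonal to $H^0(K_X)$. We define
\begin{equation}\label{vp}
v(p)=\int\big(1-p^2+(p-\eps)^2\big)A^2=
\begin{cases}
2\int(1-\eps p)A^2&\text{if }D\ne\emptyset,\\[2pt]
(1-\eps^2)\int A^2&\text{if }D=\emptyset .
\end{cases}
\end{equation}

\begin{theorem}\label{main}
Let $(X,\sigma)$ be a compact connected Poisson surface with $\sigma\not\equiv0$. The map $(g,I_+)\mapsto(p,[\omega_-])$ is a bijection from the GK structures over $(X,\sigma)$ to the pairs $(p,\kappa)$, consisting of an angle function and a positive class in $H_A$, such that
\begin{enumerate}
\item[(i)] $\del\kappa=-\frac12[dp\wedge\Omega]$ in $H^{2,1}_{\delbar}(X)$;
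\item[(ii)] if $b_1$ is even, $\kappa^2=v(p)$.
\end{enumerate}
\end{theorem}

For even $b_1$, condition (i) says that $p$ is constant on $D$, by Lemma~\ref{theta}. Thus $v(p)$ is defined, and $\kappa^2$ denotes the square of $\kappa\in H^{1,1}(X,\R)$.

\begin{proof}
\emph{Step 1: the volume of a solution of \eqref{lin}.} Suppose that $b_1$ is even and that $\psi\in\kappa$ solves \eqref{lin}. Write $\psi=\chi+\delbar\gamma+\del\bar\gamma$ with $\chi$ closed. Then $\del\psi=-\delbar\del\gamma$, so $\del\gamma-\frac12(p-\eps)\Omega$ is holomorphic. Both terms are orthogonal to $H^0(K_X)$, and hence
\begin{equation}\label{closed}
\del\gamma=\tfrac12(p-\eps)\Omega,\qquad \psi+(p-\eps)A=\chi+d(\gamma+\bar\gamma).
\end{equation}
Squaring and integrating gives $\int\psi^2+\int(p-\eps)^2A^2=\kappa^2$. Therefore (ii) is equivalent to
\begin{equation}\label{mass}
\int\psi^2=\int(1-p^2)A^2 .
\end{equation}
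Together with Proposition~\ref{dict}, this shows that (i) and (ii) are necessary.

\emph{Step 2: uniqueness.} Let $\omega,\omega'\in\kappa$ be positive solutions of \eqref{lin} and \eqref{MA} for the same $p$. Their difference $\delta=\delbar\gamma+\del\bar\gamma$ satisfies $\del\delta=0$. So $\del\gamma$ is holomorphic, and it vanishes by Lemma~\ref{hodge}(1). Thus $\delta=d(\gamma+\bar\gamma)$ is exact. By \eqref{MA} we have $\delta\wedge(\omega+\omega')=0$, so $\delta$ is anti-self-dual for the metric $\omega+\omega'$. An exact anti-self-dual form is zero. (This is Calabi's uniqueness argument, in the form used by Donaldson \cite{Do}.)

\emph{Step 3: existence.} Let $(p,\kappa)$ satisfy (i) and (ii), and choose $\omega_0\in\kappa$. By (i) there is a $(2,0)$-form $\xi$ with
\[
\del\omega_0+\tfrac12dp\wedge\Omega=\delbar\xi .
\]
By Lemma~\ref{hodge}(1), we may subtract a holomorphic form from $\xi$ and assume that $\xi=\del\gamma$. Then $\psi=\omega_0+\delbar\gamma+\del\bar\gamma$ lies in $\kappa$ and solves \eqref{lin}.

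If $b_1$ is even, $\psi$ satisfies \eqref{mass} by Step 1. If $b_1$ is odd, each form $\psi+t\tau$ lies in $\kappa$ and solves \eqref{lin}, and
\[
\int(\psi+t\tau)^2=\int\psi^2+2t\int\tau\wedge\psi .
\]
The last integral is positive because $\kappa$ is a positive class. Hence \eqref{mass} holds for $\psi+t\tau$ for exactly one $t$, and we replace $\psi$ by this form.

Proposition~\ref{solve} now gives a positive form $\omega=\psi+dd^cu$ satisfying \eqref{MA}. It still lies in $\kappa$ and solves \eqref{lin}, so it defines a GK structure by Proposition~\ref{dict}.
\end{proof}

\begin{corollary}\label{odd}
Suppose that $b_1$ is odd. There is a GK structure over $(X,\lambda\sigma)$ for some $\lambda\in\C^*$ if and only if $D$ is disconnected. For each splitting with both $D_\pm$ nonempty, the values of $\lambda$ which occur form one open ray. For such $\lambda$, every angle function with this splitting occurs.
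\end{corollary}
\begin{proof}
By Lemma~\ref{hodge}(3), condition (i) forces $[dp\wedge\Omega]\ne0$, so both $D_\pm$ are nonempty by Lemma~\ref{theta}. Conversely, if $D\ne\emptyset$ then the plurigenera vanish, so $b_1=1$. Replacing $\sigma$ by $\lambda\sigma$ does not change the angle functions, and it multiplies the nonzero class $[dp\wedge\Omega]$ by $\lambda^{-1}$. Now apply Lemma~\ref{hodge}(3) and Theorem~\ref{main}.
\end{proof}

\subsection{Examples}

\begin{example}[Hopf surfaces]
Let $X$ be a diagonal Hopf surface and $\sigma=\lambda zw\,\del_z\wedge\del_w$. Then $D$ consists of two disjoint elliptic curves; call them $D_+$ and $D_-$. The map $\del$ is injective on $H_A$. Indeed, as in Step 3, a class in its kernel has a closed representative, and this is exact because $b_2=0$. So $\kappa$ is determined by (i). For $\lambda$ on the ray of Corollary~\ref{odd}, the GK structures with this splitting correspond bijectively to the functions $f\in C^\infty(M,\R)$ in \eqref{pf}.
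\end{example}

\begin{example}[Inoue surfaces]
The necessity of a disconnected divisor in Corollary~\ref{odd} goes back to \cite{AGG}. Sufficiency was known by separate constructions: for Hopf surfaces (see \cite{AD}), for hyperbolic and some parabolic Inoue surfaces by twistor methods \cite{FP}, and for various blow-ups \cite{CG,Po}. The corollary treats these together. It applies to every parabolic Inoue surface, whose anticanonical divisor is the disjoint union of an elliptic curve and a cycle of rational curves. It also applies after any sequence of blow-ups at points of the successive anticanonical divisors, since these remain disconnected.
\end{example}

\section{Hamiltonian flows and the global potential}\label{flows}

Let $\phi$ be a real function and $V=Q\,d\phi$. On $M\setminus D$ we have $i_VA_+=I_+^*d\phi=-d^c_+\phi$. Since $V$ preserves $Q$ and $I_+=QA_+$, it follows that
\begin{equation}\label{lie}
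L_VI_+=-Q\,dd^c_+\phi .
\end{equation}
The flow construction of \cite{AGG,Gu,BGZ} moves $I_+$ by vector fields of this kind while fixing $I_-$. This leads to the following notion of class; compare \cite{ASU,AGJ}.

\begin{definition}
A smooth family of GK structures over $(X,\sigma)$ is \emph{Hamiltonian} if $\dot I_+=Q\,dd^c_+\phi_t$ for a smooth family of real functions $\phi_t$. A \emph{generalized K\"ahler class} is an equivalence class of structures joined by such families.
\end{definition}

Note that $p$ and $\omega^2$ determine the coordinate $f$ in \eqref{pf} by smooth algebraic formulas. For instance, away from $D_-$ we have
\[
e^f=\frac{|s_-|^4}{(1+p)^2}\cdot\frac{\omega^2}{|s_+|^2|s_-|^2A^2},
\]
and there is a similar formula away from $D_+$. So $f$ depends continuously on the GK structure, and smoothly in smooth families.

\begin{lemma}\label{variation}
In a smooth family of GK structures over $(X,\sigma)$, the form $\xi=\dot\omega+\dot pA$ is smooth and closed on $M$. It has type $(1,1)$ for $I_+$, and
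\[
\dot I_+=Q\xi,\qquad \xi\wedge\omega_+=-\dot p\,A^2 .
\]
\end{lemma}
\begin{proof}
Smoothness follows from \eqref{pf}, and it suffices to check the rest outside $D$. There $\xi=\dot A_+$, so $\xi$ is closed and $\dot I_+=Q\xi$. Differentiating $A_+^2=B^2$ and $A_+\wedge B=0$ gives $\xi\wedge(A_++iB)=0$, which means that $\xi$ has type $(1,1)$. By \eqref{Aplus}, $\xi\wedge\omega_+=-\xi\wedge A=-\dot pA^2$.
\end{proof}

\begin{theorem}\label{ddbar}
Two GK structures $(p,\kappa)$ and $(p',\kappa')$ over $(X,\sigma)$ lie in the same generalized K\"ahler class if and only if they have the same splitting and
\begin{equation}\label{same}
\kappa=\kappa',\qquad\int(p'-p)A^2=0 .
\end{equation}
On each class, the function $f$ of \eqref{pf} defines a homeomorphism onto $C^\infty(M,\R)/\R$. In particular, every class is contractible.
\end{theorem}
\begin{proof}
In a Hamiltonian family the splitting is constant and $\xi=dd^c_+\phi$. Then $\dot\omega$ is the $(1,1)$ component of an exact form, so $\kappa$ is constant. Also $\int\dot pA^2=-\int dd^c_+\phi\wedge\omega_+=0$, because $\omega_+$ is pluriclosed. Thus the conditions are necessary.

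Now fix a structure $(p,\kappa)$ with Hermitian form $\omega$. Let $\mathcal P$ be the convex set of angle functions $p'$ with the same splitting as $p$ and with $\int(p'-p)A^2=0$. By Lemma~\ref{theta} and \eqref{vp}, each pair $(p',\kappa)$ with $p'\in\mathcal P$ satisfies (i) and (ii), and so defines a GK structure. We can describe it as follows. The form $(p'-p)\Omega$ is orthogonal to $H^0(K_X)$, so Lemma~\ref{hodge}(1) gives $\gamma$, depending linearly and continuously on this form, with $\del\gamma=\frac12(p'-p)\Omega$. The Hermitian form is
\begin{equation}\label{family}
\omega'=\omega+\delbar\gamma+\del\bar\gamma+r\tau+dd^cu .
\end{equation}
Here the term $r\tau$ is absent if $b_1$ is even, the constant $r$ is fixed by \eqref{mass} if $b_1$ is odd, and $dd^cu$ is given by Proposition~\ref{solve}. Hence the structure depends continuously on $p'\in\mathcal P$, and smoothly along smooth paths.

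We claim that any such path, for instance a straight line, is Hamiltonian. By \eqref{family}, the form $\xi$ of Lemma~\ref{variation} is
\[
\xi=d(\dot\gamma+\dot{\bar\gamma})+\dot r\tau+dd^c\dot u ,
\]
which is exact. It has type $(1,1)$ for $I_+$, and $\int\xi\wedge\omega_+=-\int\dot p'A^2=0$. Since $\int\xi^2=0$, Lemma~\ref{hodge}(2) applied to the surface $X_+$ gives $\xi=dd^c_+\phi_t$. We normalize $\phi_t$ by $\int\phi_t\,\omega_+^2=0$. It solves the elliptic equation $dd^c_+\phi_t\wedge\omega_+=\xi\wedge\omega_+$, so it is smooth in $t$. This proves the claim. Hence the class of $(p,\kappa)$ is homeomorphic to $\mathcal P$.

Finally, for a given $f$, the function $c\mapsto\int(p_{f+c}-p)A^2$ has derivative $-\frac12\int(1-p_{f+c}^2)A^2<0$. It changes sign, because $p_{f+c}\le p$ for $c\gg0$ and $p_{f+c}\ge p$ for $c\ll0$. So it has a unique zero, which depends continuously on $f$. Thus $\mathcal P\cong C^\infty(M,\R)/\R$.
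\end{proof}

\begin{remark}
The function $f$ is a global potential in the sense of Yau's theorem. It is not a generating function like the local potential of \cite{BGZ}. Up to a fixed term it equals $\log\frac{1-p}{1+p}$, which for $D=\emptyset$ is, up to normalization, the Ricci potential of \cite{AS}. The theorem says that this quantity may be prescribed freely in each class, up to a constant.
\end{remark}

\section{Morita equivalences and their positive branes}\label{morita}

A GK structure has \emph{symplectic type} if $I_++I_-$ is invertible. It is then determined over $(X,\sigma)$ by the symplectic form $F=-2g(I_++I_-)^{-1}$, which satisfies $I_+-I_-=QF$ \cite{Gu}. For $\alpha\in H^2(M,\R)$, let $\GK_{\sigma,\alpha}$ be the space of these structures with $[F]=\alpha$.

In dimension four, $(I_++I_-)^2=-2(1+p)$. So symplectic type means that $D_-=\emptyset$, and by Corollary~\ref{odd} it forces $b_1$ to be even. Conversely, if $b_1$ is even then by (i) every structure has symplectic type, possibly after changing the sign of $I_+$, and hence of $\sigma$. From \eqref{MA} and \eqref{Aplus} we obtain
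\begin{equation}\label{Fform}
F=A_+-A=\omega-(1-p)A,\qquad F^2=2(1-p)A^2 .
\end{equation}

\begin{theorem}\label{symp}
Let $X$ be a compact connected K\"ahler surface, with Poisson structure $\sigma\not\equiv0$.
\begin{enumerate}
\item If $D\neq\emptyset$, then $\GK_{\sigma,\alpha}$ is nonempty if and only if $\alpha$ is a K\"ahler class. If $D=\emptyset$, it is nonempty if and only if $\alpha^{1,1}$ is a K\"ahler class, $\alpha\cdot[B]=0$ and $(\alpha+[A])^2=[A]^2$.
\item When nonempty, $\GK_{\sigma,\alpha}$ is a single generalized K\"ahler class. The map $F\mapsto F^2$ is a homeomorphism from it onto the convex set of volume forms $\nu$ with
\[
\int\nu=\alpha^2,\qquad \nu<2\,\Omega\wedge\overline\Omega\ \text{ on }M\setminus D .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{closed} and \eqref{Fform}, we have $[F]=\kappa$ if $D\ne\emptyset$, and $[F]=\kappa+(\eps-1)[A]$ if $D=\emptyset$. By Remark~\ref{kahlercone}, the positive classes $\kappa$ are the K\"ahler classes.

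Suppose that $D\neq\emptyset$, and take $D_+=D$, $|s_-|=1$ and $f=c$ constant in \eqref{pf}. Then
\[
v(p_c)=4\int\frac{e^c|s_+|^2}{1+e^c|s_+|^2}\,A^2 .
\]
This increases continuously from $0$ to $4\int A^2=\infty$. So (ii) can be satisfied for every K\"ahler class. If $D=\emptyset$, the stated conditions say exactly that $\alpha+[A]=\kappa+\eps[A]$, where $\kappa$ is K\"ahler, $\eps$ is real and $\kappa^2=(1-\eps^2)[A]^2$. This forces $|\eps|<1$, and then the constant angle function $\eps$ satisfies (ii). Part 1 now follows from Theorem~\ref{main}.

All structures in $\GK_{\sigma,\alpha}$ have $D_-=\emptyset$, $\kappa=\alpha^{1,1}$ and $2\int(1-p)A^2=\alpha^2$. By Theorem~\ref{ddbar} they lie in one class. They fill this class, because a Hamiltonian family has $\dot F=dd^c_+\phi$. Finally, $\nu=2(1-p)A^2$ is a homeomorphism from the angle functions with $D_-=\emptyset$ to the volume forms with $\nu<4A^2$. It takes the set $\mathcal P$ in the proof of Theorem~\ref{ddbar} to the volume forms of mass $\alpha^2$.
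\end{proof}

If $D\ne\emptyset$, we may combine this with Yau's theorem. The GK metrics in a class $\alpha$ then correspond, by equating volume forms, to the ordinary K\"ahler forms $\omega_\alpha+dd^cK$ in $\alpha$ whose square is less than $2\,\Omega\wedge\overline\Omega$.

We now describe the Morita equivalences. The Poisson structure $Q$ is integrable, because it is invertible on a dense open set \cite{De}, and hence so is $\sigma$ \cite{LSX}. By \cite[Theorem 4.3]{BGZ}, a GK structure of symplectic type is equivalent to a holomorphic symplectic Morita equivalence
\[
(X_+,\sigma_+)\xleftarrow{\ \pi_+\ }(Z,\Omega_Z)\xrightarrow{\ \pi_-\ }(X_-,\sigma_-)
\]
with a positive brane bisection $\cL$. A \emph{brane bisection} is a section $\lambda$ of $\pi_-$ such that $\pi_+\circ\lambda$ is a diffeomorphism and $F=\lambda^*\Omega_Z$ is real. It is \emph{positive} if $F$ tames $I_-$.

For a real function $h$ on $X_+$, let $Y_h=(\Im\Omega_Z)^{-1}\pi_+^*dh$. This vector field is tangent to the fibres of $\pi_-$ and projects under $\pi_+$ to $Q\,dh$. As in \cite[Section 8]{BGZ}, and in any dimension, the equality $i_{Y_h}\Omega_Z=\pi_+^*(-d^c_+h+i\,dh)$ gives
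\begin{equation}\label{lieZ}
L_{Y_h}\Omega_Z=-\pi_+^*dd^c_+h .
\end{equation}

\begin{theorem}\label{branes}
Let $(Z,\Omega_Z,\cL)$ correspond to an element of $\GK_{\sigma,\alpha}$ on a compact surface. Then every element of $\GK_{\sigma,\alpha}$ is induced by a brane bisection of the same $Z$, which is Hamiltonian isotopic to $\cL$ through positive brane bisections. Conversely, every positive brane bisection smoothly homotopic to $\cL$ induces an element of $\GK_{\sigma,\alpha}$. In particular, $Z$ and $(X_+,\sigma_+)$ are determined up to isomorphism by $(X,\sigma,\alpha)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{symp}, the given structure $F_0$ is joined to any other element of $\GK_{\sigma,\alpha}$ by a family with $\dot F_t=dd^c_t\phi_t$. Here $d^c_t$ refers to $I_t=I_-+QF_t$. Let $\Psi_t$ be the flow of $Q\,d\phi_t$. By \eqref{lie}, $\Psi_t^*I_t=I_0$. The inverse $\Phi_t=\Psi_t^{-1}$ is the flow of $Q\,dh_t$, where $h_t=-\phi_t\circ\Psi_t$.

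The vector field $Y_{h_t}$ is complete, since it is a right-invariant vector field on the groupoid underlying $Z$ and $M$ is compact. Let $\lambda_t$ be the image of the section $\cL$ under its flow. Then $\pi_-\circ\lambda_t=\mathrm{id}$ and $\pi_+\circ\lambda_t=\Phi_t$. By \eqref{lieZ},
\[
\frac{d}{dt}\lambda_t^*\Omega_Z=-\Phi_t^*dd^c_0h_t=-dd^c_t(h_t\circ\Phi_t)=dd^c_t\phi_t .
\]
So $\lambda_t$ is a positive brane bisection inducing $F_t$. By \cite[Theorem 4.3]{BGZ}, the Morita equivalence of $F_t$ is therefore isomorphic to $Z$, by an isomorphism covering $\Phi_t$ and the identity of $X_-$. The converse holds because $[\lambda^*\Omega_Z]$ is invariant under smooth homotopy.
\end{proof}

It is shown in \cite[Theorem 8.2]{BGZ} that a structure of symplectic type arises \emph{locally} by deforming the degenerate structure $F=0$. On compact surfaces there is a global version, in which closed $(1,1)$-forms take the place of Hamiltonians.

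\begin{proposition}\label{path}
Every GK structure $F$ of symplectic type over $(X,\sigma)$ is the endpoint of a smooth family $F_t$, $0\le t\le1$, with $F_0=0$, such that $F_t$ is a GK structure of symplectic type over $(X,\sigma)$ for $t>0$. The closed form $\dot F_t$ has type $(1,1)$ for $I_t=I_-+QF_t$. If $D\ne\emptyset$, then $[F_t]=t[F]$.
\end{proposition}
\begin{proof}
Write $\omega=\chi+\delbar\gamma+\del\bar\gamma$ as in \eqref{closed}, and put
\[
p_t=1-t^2(1-p),\qquad c_t=\Big(\frac{2-t^2(1-\eps)}{1+\eps}\Big)^{1/2},
\]
\[
\psi_t=c_t\chi+t(\delbar\gamma+\del\bar\gamma),\qquad\mu_t=(1-p)(1+p_t)A^2 .
\]
For $t>0$, \eqref{vp} shows that $(p_t,tc_t\kappa)$ satisfies (i) and (ii), and $t\psi_t$ solves \eqref{lin} for $p_t$. So \eqref{mass} gives $\int\psi_t^2=\int\mu_t$, and by continuity this also holds at $t=0$. Proposition~\ref{solve} provides positive forms $\tilde\omega_t=\psi_t+dd^cu_t$ with $\tilde\omega_t^2=\mu_t$, smooth in $t\in[0,1]$. For $t>0$, the pair $(p_t,t\tilde\omega_t)$ solves \eqref{lin} and \eqref{MA}, and for $t=1$ it is $(p,\omega)$. We may therefore take $F_t=t\tilde\omega_t-t^2(1-p)A$. The type of $\dot F_t$ is given by Lemma~\ref{variation}. If $D\neq\emptyset$, then $\eps=c_t=1$, so $[F_t]=t\kappa$.
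\end{proof}

\begin{example}[Del Pezzo surfaces]
Let $X$ be a del Pezzo surface, and let $\alpha=2\pi\ell\,c_1(X)$ with $\ell>0$. Hitchin \cite{Hi2} constructed elements of $\GK_{\sigma,\alpha}$ for small $\ell$, by flowing along the vector field $Q\,d\log(\mu/B^2)$ for a suitable volume form $\mu$. This vector field extends smoothly across $D$. Theorem~\ref{symp} gives elements for all $\ell>0$.

Each of them comes from Hitchin's construction with a time-dependent $\mu$. Indeed, in Proposition~\ref{path} the form $\dot F_t$ represents $\alpha$. By the $\del\delbar$-lemma on $(M,I_t)$, it is $\ell$ times the Ricci form of a volume form $\mu'_t$. Outside $D$ this reads $\dot F_t=-\frac\ell2dd^c_t\log(\mu'_t/B^2)$. By \eqref{lie}, $I_t$ is obtained from $I_-$ by the flow of a multiple of $Q\,d\log(\mu'_t/B^2)$. In particular $(X_+,\sigma_+)\cong(X_-,\sigma_-)$. On $\C P^2$ this accounts for all GK structures with $Q\not\equiv0$, up to the sign of $I_+$.
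\end{example}

\section{Higher dimensions}\label{higher}

Let $(X,\sigma)$ now be a compact connected holomorphic Poisson manifold of any complex dimension $n$. We do not assume that $X$ is K\"ahler. For a GK structure, the endomorphism $P=-\frac12(I_+I_-+I_-I_+)$ is $g$-symmetric and commutes with $I_\pm$. We call the structure \emph{acute} if $P$ is positive definite. A K\"ahler structure has $P=1$, so all its small deformations are acute. In dimension four, with $Q\not\equiv0$, the condition is $p>0$.

\begin{theorem}\label{acute}
The map $F\mapsto F^n$ is injective on the acute structures in $\GK_{\sigma,\alpha}$. If $\sigma$ is integrable, the image of the acute structures is open in the space of volume forms of mass $\alpha^n$.
\end{theorem}
\begin{proof}
Decomposing $F^{-1}=-\frac12(I_++I_-)g^{-1}$ into types with respect to $I_-$ gives
\begin{equation}\label{inverse}
F^{-1}=-I_-h+S,\qquad h=\tfrac12(1+P)g^{-1},\qquad S=-\tfrac12(I_+-PI_-)g^{-1}=\tfrac12I_-Q .
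\end{equation}
Here $h$ is a Hermitian metric on $T^*M$, and the bivector $S$ depends only on $(X,\sigma)$. Since $(I_+-PI_-)^2=P^2-1$, we have $(Sh^{-1})^2=-(1-P)(1+P)^{-1}$. So the structure is acute exactly when the operator norm of $S$ with respect to $h$ is less than $1$, that is, when
\[
2|S(\xi,\zeta)|<h(\xi,\xi)+h(\zeta,\zeta)\qquad\text{for all }(\xi,\zeta)\ne(0,0).
\]
This condition is convex in $h$.

Let $F_0,F_1\in\GK_{\sigma,\alpha}$ be acute, with $F_0^n=F_1^n$. Fix a point, and put $k=F_1^{-1}-F_0^{-1}$ and $\Pi_t=F_0^{-1}+tk$. Then $\Pi_t=-I_-h_t+S$, where $h_t=(1-t)h_0+th_1$. In an $h_t$-orthonormal frame we have $\Pi_t=\mathsf J+S$, where $\mathsf J$ is an orthogonal complex structure. The matrix $S$ is skew, anticommutes with $\mathsf J$, and has $\|S\|<1$. The matrix $k$ is skew and commutes with $\mathsf J$.

The positive matrix $R=(1-S^2)^{-1/2}$ commutes with $\mathsf J$ and $S$, and $\Pi_t^{-1}=-(\mathsf J+S)R^2$. Set $m=RkR$. Then
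\begin{align*}
-\frac{d^2}{dt^2}\log\det\Pi_t&=\tr\big((\mathsf J+S)m(\mathsf J+S)m\big)\\
&=|m|^2+\tr(SmSm)\ \geq\ (1-\|S\|^2)\,|m|^2 .
\end{align*}
The cross terms have dropped out because they anticommute with $\mathsf J$. Thus $\log\det\Pi_t$ is concave on $[0,1]$, strictly so if $k\neq0$. It takes equal values at the two endpoints. Its derivative at $t=0$ therefore satisfies
\[
\tr(F_0F_1^{-1})-2n\ge0,
\]
with equality only where $k=0$. On the other hand,
\[
\int\big(\tr(F_0F_1^{-1})-2n\big)F_1^n=2n\int(F_0-F_1)\wedge F_1^{n-1}=0 .
\]
Hence $k=0$ everywhere, which proves injectivity.

For openness, let $(Z,\Omega_Z,\cL)$ correspond to an acute structure $F$. Identify a neighbourhood of $\cL$ in $(Z,\Im\Omega_Z)$ symplectically with a neighbourhood of the zero section of $T^*M$. If $\phi$ is smooth and $C^2$-small, the graph $\lambda_\phi$ of $d\phi$ is a brane bisection which induces an acute element of $\GK_{\sigma,\alpha}$. Its volume form is $\nu$ exactly when
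\[
E(\phi,\nu):=\lambda_\phi^*\big((\Re\Omega_Z)^n-\pi_-^*\nu\big)=0 .
\]
For $\phi\in C^{2,a}/\R$ and $\nu\in C^3$ of mass $\alpha^n$, this is a $C^1$ map into the top-degree forms of class $C^{0,a}$ and integral zero.

We compute its derivative in $\phi$ at $(0,F^n)$. Up to sign, the variation of the brane is $Y_\phi$ plus a vector field tangent to $\cL$. The tangential part contributes nothing, since $E(0,F^n)=0$. Also $Y_\phi$ preserves $\pi_-^*\nu$. By \eqref{lieZ}, the derivative is
\[
\phi\mapsto\pm n\,dd^c_+\phi\wedge F^{n-1}.
\]
This operator is elliptic, because $F$ tames $I_+$. It has index zero, and its kernel consists of the constants, so it is an isomorphism between the spaces above. The implicit function theorem gives a solution for each $\nu$ near $F^n$. By elliptic regularity, the solution is smooth when $\nu$ is.
\end{proof}

\begin{remark}
In any dimension, then, the Morita equivalence and brane of an acute structure are determined by $(X,\sigma,\alpha)$ and one global function. For $n\geq3$ we have not shown that the image in Theorem~\ref{acute} is connected, nor that acuteness can be dropped. The argument in dimension four works because, by \eqref{Fform}, the volume form $F^2$ determines the $(2,0)$ component of $F$. This fails for $n\ge3$, and the full analogue of Theorem~\ref{symp} remains open there.
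\end{remark}

\end{document}
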